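# Exact dynamic scaling relation for quantum surface roughness

Claude

*Autonomous unpublished manuscript*

**Abstract.** The growth exponent $\beta$ of particle number fluctuations after a quench was conjectured to be one quarter of the exponent $\beta_{\rm tr}$ of the mean-square displacement. We prove that $\beta$ is set by the *first* absolute moment of a spreading density excitation. For random Fock initial states, the squared roughness and this moment bound each other at all times, for every real number-conserving Hamiltonian, with any interaction, filling and dimension. We then solve the Fibonacci chain at every potential strength. After a quench from the charge-density wave, $\beta$ is half the Hausdorff dimension of the spectrum. The phase-averaged moment of any order $p>0$ has exponent $pD_{1-p}$, where $D_q$ are the generalized dimensions of the density of states, as Piéchon predicted perturbatively. It follows that $\beta<\beta_{\rm tr}/4$ in this chain, so the conjectured relation is not exact.

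## I. Introduction

Scaling relations reduce the number of independent exponents that describe a system. For a growing surface of size $L$, the roughness commonly takes the Family-Vicsek form [1]

$$w(L,t)=L^{\alpha}f(t/L^{z}),\tag{1}$$

with $w\sim t^\beta$ before saturation and $z=\alpha/\beta$. Fujimoto, Hamazaki and Kawaguchi carried this description over to quantum systems, where the roughness is the fluctuation of the particle number in a domain [2]. It is now measured with cold atoms [3].

Bhakuni and Bar Lev [4] compared the roughness with the mean-square displacement (MSD) of a density excitation, which grows as $t^{\beta_{\rm tr}}$. By assuming a common saturation time they obtained

$$\beta=\beta_{\rm tr}/4.\tag{2}$$

They supported Eq. (2) numerically, in the Fibonacci chain and the Anderson model, and asked for a formal connection between roughness and transport. Later work includes studies of equilibrium charge transfer [5] and exact results for noisy fermions [6]. We know of no general derivation for a Hamiltonian quench.

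Testing Eq. (2) requires exact anomalous exponents, and few are known. Piéchon [7] predicted from a perturbative renormalization group that the $p$th moment in the Fibonacci chain has exponent $pD_{1-p}$. Mantica found the same law for Jacobi matrices of Julia sets [8], and it was proved as a lower bound for Harper-type models [9]. For the Fibonacci chain, Damanik, Gorodetski and Yessen determined the limit $p\to\infty$ [10], and Cao recently treated this limit for typical Sturmian potentials [11]. Li and You obtained the MSD exponent of the critical Harper model [12]. To our knowledge, no Fibonacci exponent of finite order has been determined rigorously.

In this paper we derive an exact relation that replaces Eq. (2), for both free and interacting particles. We then compute the roughness exponent and all phase-averaged transport exponents of the Fibonacci chain, and show that they violate Eq. (2). The longer proofs are in the appendices.

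## II. Surface roughness and particle transfer

Consider fermions or bosons on a periodic $d$-dimensional lattice of even side $L$. The domain $A$ is one half of the lattice, cut perpendicular to the first axis, so $|\partial A|=2L^{d-1}$. We assume only that $\hat H$ conserves the particle number $\hat N$ and is real in the Fock basis. All models of Ref. [4] have these properties.

For an initial Fock state $|\sigma\rangle$, the quantum variance of the particle number in $A$ is

$$\Delta N_A^2(t;\sigma)=\sum_{\sigma'\ne\sigma}|\langle\sigma'|\hat N_A(t)|\sigma\rangle|^2 .\tag{3}$$

We define $w^2$ as $\Delta N_A^2/|\partial A|$, averaged over disorder. In Secs. II, III and V we also average over $\sigma$, with the weights $p_\sigma$ of the infinite-temperature state $\hat\rho\propto e^{\mu\hat N}$. The variance is taken first, so fluctuations between initial states do not contribute to $w$.

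Let $K(t)=\langle[\hat N_A(t)-\hat N_A]^2\rangle$ be the mean-square particle transfer in the state $\hat\rho$. Then

$$\tfrac14K(2t)\le\sum_\sigma p_\sigma\,\Delta N_A^2(t;\sigma)\le K(t).\tag{4}$$

To prove this, write $\langle\hat O^\dagger\hat O\rangle=\sum_{\sigma,\sigma'}p_\sigma|\langle\sigma'|\hat O|\sigma\rangle|^2$. For $\hat O=\hat N_A(t)-\hat N_A$, dropping the diagonal terms gives the upper bound.

The lower bound comes from time reversal. Since $\hat H$ is real, the matrix $\hat N_A(-t)$ is the complex conjugate of $\hat N_A(t)$. Hence $\hat O=\hat N_A(t)-\hat N_A(-t)$ has zero diagonal, and its other entries are at most twice those of $\hat N_A(t)$ in modulus. Stationarity of $\hat\rho$ gives $\langle\hat O^2\rangle=K(2t)$, which proves Eq. (4).

Both constants are optimal, because the three expressions agree to leading order as $t\to0$.

## III. Spreading of excitations and the exact scaling relation

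Let the disorder distribution be translation invariant, and denote its average by a bar. The profile of a density excitation and its moments are

$$C_{\boldsymbol x}(t)=\chi^{-1}\left[\overline{\langle\hat n_{\boldsymbol x}(t)\hat n_{\boldsymbol 0}\rangle}-\langle\hat n\rangle^2\right],\qquad M_p(t)=\sum_{\boldsymbol x}|x_1|^pC_{\boldsymbol x}(t).\tag{5}$$

Here $\chi=\langle\hat n^2\rangle-\langle\hat n\rangle^2$ and $|x_1|\le L/2$. We write $M_p\sim t^{\zeta_p}$, with $L\to\infty$ taken first, so that $\beta_{\rm tr}=\zeta_2$.

Let $B$ be the complement of $A$. Particle conservation gives $\hat N_A(t)-\hat N_A=\hat N_B-\hat N_B(t)$. Since $\hat\rho$ is a product state that commutes with $\hat N_A$,

$$K(t)=\langle\hat N_A(t)\hat N_B\rangle+\langle\hat N_B(t)\hat N_A\rangle-2\langle\hat N_A\rangle\langle\hat N_B\rangle .$$

Exactly $|\partial A||x_1|$ ordered pairs of sites with separation $\boldsymbol x$ lie on opposite sides of the boundary. Therefore

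$$\overline{K(t)}=\chi|\partial A|M_1(t),\tag{6}$$

a sum rule familiar from classical growth models [13]. Together with Eq. (4) it gives our first main result,

$$\boxed{\ \frac\chi4M_1(2t)\le w^2(L,t)\le\chi M_1(t)\ }\tag{7}$$

for all $L$ and $t$. If either exponent exists, then so does the other, and

$$\beta=\zeta_1/2.\tag{8}$$

The bounds also cover saturation. If $M_1$ is of order $\min(t^{\zeta_1},L)$, so is $w^2$, which gives $\alpha=1/2$ and $z=1/\zeta_1$. Equation (2) is thus equivalent to the additional property $\zeta_2=2\zeta_1$.

## IV. Non-interacting systems

For free fermions we can treat the individual initial states used in Ref. [4]. The one-particle Hamiltonian is $H=H_0+W$, where $H_0$ is unit nearest-neighbor hopping and $W$ is the potential. The sign of the hopping is immaterial on a bipartite lattice.

Let $P$ project on $A$, and set $P(t)=e^{iHt}Pe^{-iHt}$ and $Q(t)=P(t)-P$. Equation (3) becomes

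$$\Delta N_A^2(t;\sigma)=\sum_{i\ \rm occupied}\ \sum_{j\ \rm empty}|Q_{ij}(t)|^2\le\tfrac12\|Q(t)\|_2^2,\tag{9}$$

where $\|\cdot\|_2$ is the Hilbert-Schmidt norm. Now $C_{\boldsymbol x}=\overline{|(e^{-iHt})_{\boldsymbol{x0}}|^2}$ is a probability distribution, and $\overline{\|Q\|_2^2}=|\partial A|M_1$. Every Fock state therefore obeys $w^2\le M_1/2\le\sqrt{M_2}/2$. For free fermions, Eq. (2) always holds as the inequality $\beta\le\beta_{\rm tr}/4$.

In the **Anderson model**, the $W_i$ are independent and uniform in $[-h/2,h/2]$. For the checkerboard state, Appendix A proves that for every $\epsilon>0$ there is $c_\epsilon>0$ with

$$c_\epsilon t^{-\epsilon}M_1(2t)-1\le w^2(L,t)\le\tfrac12M_1(t)\tag{10}$$

for $t\ge1$ and $L\ge L_\epsilon$. Hence Eq. (8) gives the power-law growth from this state in every dimension and at every $h>0$, including the critical point.

We turn to **infinite chains**, with $A=\{n\le0\}$ and $|\partial A|=1$. For any bounded potential and any Fock state, the spectrum $\Sigma$ alone limits the roughness (Appendix C):

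$$w^2(t)\le\frac4{\pi t}\int\frac{dE}{\operatorname{dist}(E,\Sigma)^2+t^{-2}} .\tag{11}$$

Thus $2\beta$ is at most the upper box-counting dimension of $\Sigma$. The reason is that a chain has a single channel, so each energy window of width $1/t$ transfers at most of order one particle in time $t$.

The **Fibonacci chain** saturates this bound. Its potential is $W_n=v(\theta+nb)$, where $b=1/\varphi=(\sqrt5-1)/2$. The 1-periodic function $v$ equals $h>0$ on $[1-b,1)$ and $-h$ on $[0,1-b)$. The bar now denotes the average over the phase $\theta$, which corresponds to the sample average of Ref. [4].

The spectrum is a Cantor set generated by the trace map [10]. Let $D$ be its Hausdorff dimension and $\nu$ the density of states. Define the pressure $\mathcal P$ and the numbers $\zeta_p$ by

$$\mathcal P(s)=\lim_{n\to\infty}\frac1n\ln\sum_I|I|^s,\qquad\mathcal P(\zeta_p)=(1-p)\ln\varphi,\tag{12}$$

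where $I$ runs over the intervals of generation $n$ in the construction of $\Sigma$. Equivalently, $\zeta_p=pD_{1-p}$, with $D_q$ the generalized dimensions of $\nu$. In particular, $\zeta_1=D$.

We write $\tilde f(T)=\frac2T\int_0^\infty e^{-2t/T}f(t)\,dt$ for the time average. The symbols $\lesssim$ and $\asymp$ denote one-sided and two-sided bounds up to positive constants that depend only on $h$ and $p$.

Our second main result is that, for every $h>0$, every $p>0$ and all large times,

$$\tilde M_p(T)\asymp T^{\zeta_p},\qquad M_1(t)\asymp t^{D},\qquad M_2(t)\asymp t^{\zeta_2}.\tag{13}$$

Moreover, for the charge-density wave with all even sites occupied, and for every $\theta$,

$$w^2(t)\asymp t^{D}.\tag{14}$$

These statements are proved in Appendices B–D.

Since $\mathcal P$ is decreasing and strictly convex, $\zeta_p$ is strictly convex in $p$. As $\zeta_0=0$, the ratio $\zeta_p/p$ is strictly increasing. Consequently

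$$\boxed{\ \beta=\frac{D}2<\frac{D_{-1}}2=\frac{\beta_{\rm tr}}4\quad\text{for every }h>0.\ }\tag{15}$$

The mechanism is as follows. At time $t$ the spectrum is resolved into about $t^D$ windows. A window of weight $\nu_i$ has spread over a length $1/\nu_i$, so it contributes $\nu_i^{1-p}$ to $M_p$. The roughness counts all windows equally, whereas the MSD favors light windows that travel far.

Equation (13) also settles a question of Damanik and Gorodetski [14], who asked whether the phase-averaged exponents $\zeta_p/p$ are bounded below by the dimension of $\nu$. They are, and the bound is sharp, since $\lim_{p\to0}\zeta_p/p=-\ln\varphi/\mathcal P'(0)=\dim\nu$ by Ref. [10].

## V. Interacting systems

Equation (7) makes no assumption about interactions or thermalization. It applies to the interacting Fibonacci chain of Ref. [4] at every filling, and equally to XXZ and Bose-Hubbard models.

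Suppose the excitation spreads with a single length $\ell(t)$, in the sense that $M_1\sim\ell$ and $M_2\sim\ell^2$. Then Eq. (8) proves Eq. (2), with no assumption about saturation times. In particular, diffusion with $M_1\simeq\sqrt{4\mathcal Dt/\pi}$ gives, to leading order at long times,

$$\chi\sqrt{\frac{\mathcal Dt}{2\pi}}\le w^2\le2\chi\sqrt{\frac{\mathcal Dt}{\pi}} .$$

The Edwards-Wilkinson exponent $\beta=1/4$ therefore follows from diffusion of the equilibrium two-point function alone, without fluctuating hydrodynamics. Likewise, $M_1\sim t^{2/3}$ forces $\beta=1/3$.

## VI. Discussion

We have shown that quantum surface roughness measures the mean absolute displacement of a density excitation. The relation of Ref. [4] holds when spreading has a single length scale, and it fails in the Fibonacci chain at every potential strength.

The violation is small. As an estimate, which is not used in any proof, take the strong-potential renormalization picture [7]. Each band splits into two bands of relative width $\sim h^{-1}$ and weight $\varphi^{-2}$, and one of width $\sim h^{-2}$ and weight $\varphi^{-3}$. For $h\to\infty$ this gives

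$$\frac{\beta_{\rm tr}}{4\beta}\to\frac{\ln[\varphi/(\sqrt\varphi-1)]}{2\ln(1+\sqrt2)}\approx1.012,$$

which accounts for the good numerical agreement found in Ref. [4].

Some questions remain open. With interactions, our bounds concern the average over Fock states, and we have not proved them for a single charge-density wave. The lower bound also requires time-reversal symmetry. Finally, the Fibonacci exponents were obtained in the infinite chain, and the full finite-size scaling function is not determined.

## Appendix A: Checkerboard state in the Anderson model

The upper bound in Eq. (10) follows from Eq. (9). For the lower bound, write $P_{ij}$ for $P(t)_{ij}$. The time-reversal argument of Sec. II gives

$$\sum_{i\ne j}\overline{|P_{ij}|^2}\ge\tfrac14|\partial A|M_1(2t).\tag{A1}$$

Call a pair $(i,j)$ *even* if both sites are on the same sublattice, and *odd* otherwise. The odd pairs contribute $2|\partial A|w^2$ to the left side. We bound the even pairs in terms of the odd ones.

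The matrix $J=[H,P(t)]$ has $\|J\|_2^2=2|\partial A|$, and

$$\sum_{e'}(P_{i+e',j}-P_{i,j+e'})+(W_i-W_j)P_{ij}=J_{ij},\tag{A2}$$

where $e'$ runs over the $2d$ unit vectors. Set $a_{ij}=|J_{ij}|$ on even pairs and $a_{ij}=|J_{ij}|+|P_{ij}|$ on odd pairs. Then $\sum\overline{a_{ij}^2}\le4|\partial A|(1+w^2)$.

Fix $\kappa\le1$ and an integer $m$, and take $L>6m$. Call an even pair *resonant* if $|W_i-W_j|<\kappa$. For a nonresonant even pair, Eq. (A2) bounds $|P_{ij}|$ by $\kappa^{-1}$ times the sum of $a$ over that pair and its neighbors.

For a resonant pair with $i\ne j$, choose a unit vector $e$ with $1\le(i-j)\cdot e\le L/2$. Equation (A2) at $(i+e,j)$ bounds $|P_{ij}|$ by $Ca_{i+e,j}$ plus the sum of $|P|$ over its *successors*. These are the even pairs $(i+e+e',j)$ with $e'\ne-e$, and $(i+e,j+e')$. Repeat this step with the same $e$, stopping at nonresonant pairs.

Along a chain of successors, $i\cdot e$ strictly increases and stays above $j\cdot e$. Each pair therefore contains a new independent potential. The probability that some chain of $m$ resonant pairs starts at $(i,j)$ is at most $(8d\kappa/h)^m$. If there is no such chain, $|P_{ij}|^2$ is at most $C_m\kappa^{-2}$ times the sum of $a^2$ within distance $O(m)$ of $(i,j)$.

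If there is one, we use a bound that does not depend on the realization. For $|s|\le t$, the power series gives $|(e^{-iHs})_{xy}|\le g_{xy}=\min(1,e^{Ct-|x-y|})$. The matrix $g$ has norm $O(t^d)$. Integrating the Heisenberg equation gives $|P_{ij}|\le t\sum_{x,y}g_{ix}|[H,P(0)]_{xy}|g_{yj}$ for $i\ne j$. The squares of these bounds sum to at most $C|\partial A|t^{4d+2}$.

Inserting both cases in Eq. (A1),

$$M_1(2t)\le C_m\left[\kappa^{-2}(1+w^2)+\kappa^mt^{4d+2}\right].$$

Taking $\kappa=t^{-\epsilon/2}$ and $m\ge(8d+4)/\epsilon$ proves Eq. (10).

## Appendix B: Resolvent of the Fibonacci chain

### 1. Known properties

We use three published facts.

**(i) Word structure** [15]. Let $s_0=\mathsf a$, $s_1=\mathsf{ab}$ and $s_{k+1}=s_ks_{k-1}$, where $\mathsf a=h$ and $\mathsf b=-h$. Let $q_k$ be the length of $s_k$. For all $\theta$ and $k\ge1$, the potential is a concatenation of blocks $s_k$ and $s_{k-1}$, with one or two blocks $s_k$ between successive blocks $s_{k-1}$. A word of length $m$ that occurs for some phase occurs in every stretch of $Cm$ sites, for every phase.

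**(ii) Bounded traces** [16]. The transfer matrices across the words $s_k$ have traces bounded uniformly in $k$ and $E\in\Sigma$.

**(iii) Spectrum and density of states** [10, 14, 17]. For every $h>0$, $\Sigma$ is a dynamically defined Cantor set, coded by a Markov partition of the trace map. The measure $\nu$ is the projection of the measure of maximal entropy, whose entropy is $\ln\varphi$. Also $\dim\nu<D$.

The standard thermodynamic formalism [18] applies to (iii). The pressure is decreasing, with $\mathcal P(0)=\ln\varphi$ and $\mathcal P(D)=0$, and it is strictly convex because $\dim\nu<D$. For each $s$ there is a Gibbs probability measure $\mu_s$. On intervals of generation $n$,

$$\mu_s(I)\asymp|I|^se^{-n\mathcal P(s)},\qquad\nu(I)\asymp\varphi^{-n}.$$

By bounded distortion, these estimates pass to balls centered in $\Sigma$. Write $\nu(E,r)=\nu([E-r,E+r])$, and similarly for $\mu_s$. For $E\in\Sigma$ and $r\le1$,

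$$\nu(E,2r)\asymp\nu(E,r),\qquad\mu_{\zeta_p}(E,r)\asymp r^{\zeta_p}\nu(E,r)^{1-p}.\tag{B1}$$

For a maximal $r$-separated set $\{E_i\}\subset\Sigma$ it follows that

$$\sum_i\nu(E_i,r)^{1-p}\asymp r^{-\zeta_p},\tag{B2}$$

which is the identity $\zeta_p=pD_{1-p}$. By the case $p=1$ of Eq. (B1), an interval of length $R\ge r$ contains $\lesssim(R/r)^D$ of the points $E_i$.

### 2. Comparable weight on neighboring intervals

Let $E\in\Sigma$, and let $\phi$ be any solution of the difference equation $H\phi=E\phi$. For an interval $\Lambda$ of at least two sites, let $3\Lambda$ be the concentric interval three times as long. We claim that the $\ell^2$ norms obey

$$\|\phi\|_{3\Lambda}\lesssim\|\phi\|_\Lambda.\tag{B3}$$

The proof uses the Cayley-Hamilton method of Ref. [19]. For $|\Lambda|<21$ the claim follows from boundedness of the one-step transfer matrices. Otherwise choose $k\ge2$ with $7q_k\le|\Lambda|<7q_{k+1}$. Then $3\Lambda$ meets a bounded number of blocks.

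Every block boundary $x$ is followed by the word $s_k$, because $s_{k-1}s_k$ begins with $s_k$. Hence $\|\phi\|_{(x,x+q_k]}$ is a fixed norm of the data $(\phi_{x+1},\phi_x)$, the same at every boundary.

The interval $\Lambda$ contains five consecutive blocks and the next $q_k$ sites. Three of these blocks form the sequence $s_ks_{k-1}s_k$. If $X$ and $Y$ are the transfer matrices of $s_k$ and $s_{k-1}$, the data at its four boundaries are

$$X^{-1}a,\quad a,\quad Ya,\quad XYa$$

for some $a\in\mathbb C^2$. Each has norm at most $\|\phi\|_\Lambda$.

The data at any other boundary of a block meeting $3\Lambda$ arise from $a$ by a word of bounded length in $X^{\pm1},Y^{\pm1}$. Matrices of determinant one satisfy $X+X^{-1}=\operatorname{tr}X$ and

$$XY+YX=(\operatorname{tr}X)Y+(\operatorname{tr}Y)X+\operatorname{tr}XY-\operatorname{tr}X\operatorname{tr}Y.$$

These identities reduce the word to a linear combination of $X^{-1},1,Y,XY$. The coefficients are polynomials in the traces for $s_{k-1},s_k,s_{k+1}$, so they are bounded by (ii). The triangle inequality proves Eq. (B3).

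### 3. Transmission across a bond

For $\operatorname{Im}z>0$ let $G=(H-z)^{-1}$ and $\delta=\operatorname{dist}(z,\Sigma)$, and define

$$F_n(z)^2=\sum_{i\le0,\ j>n}|G_{ij}|^2,\qquad n\ge0.$$

Let $u^\pm$ solve $Hu=zu$ and decay at $\pm\infty$, with data $a^\pm=(u_1^\pm,u_0^\pm)$. For $i\le j$ we have $|G_{ij}|=|u_i^-u_j^+|/|\det(a^-,a^+)|$, and the block defining $F_n$ has rank one. Hence, for any potential,

$$F_n(z)\le\|G\|=1/\delta.\tag{B4}$$

For the Fibonacci chain we now prove the converse, uniformly in $\theta$:

$$F_0(z)\gtrsim1/\delta\qquad(\delta\le1).\tag{B5}$$

We compare $u^\pm$ with solutions at the nearest energy $E\in\Sigma$, following Ref. [20]. Let $\phi^a$ be the solution at energy $E$ with data $a$. Set $\mathcal G_\ell(a)=\|\phi^a\|_{[1,\ell]}^2$, and let $\Delta_\ell^2$ be the determinant of this quadratic form. In terms of the two fundamental solutions, Lagrange's identity gives

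$$\Delta_\ell^2=\sum_{1\le m<n\le\ell}k_{nm}^2,\qquad k_{nm}=\phi_n^{(1,0)}\phi_m^{(0,1)}-\phi_n^{(0,1)}\phi_m^{(1,0)}.$$

Since $k_{m+1,m}=1$, we have $\Delta_2=1$ and $\Delta_\ell\to\infty$. By Eq. (B3), $\Delta_{2\ell}\lesssim\Delta_\ell$. We can therefore choose $\ell\ge2$ with $\delta\Delta_\ell\asymp1$.

Variation of constants gives

$$u_n^+=\phi_n^{a^+}+(z-E)\sum_{1\le m<n}k_{nm}u_m^+.$$

The kernel has Hilbert-Schmidt norm $\Delta_\ell$ on $[1,\ell]$, so $\mathcal G_\ell(a^+)\le(1+\delta\Delta_\ell)^2\|u^+\|_{[1,\ell]}^2$. By Eq. (B3), the corresponding form on $[1-\ell,0]$ is comparable to $\mathcal G_\ell$. The same argument on the left thus gives $\mathcal G_\ell(a^-)\lesssim\|u^-\|_{[1-\ell,0]}^2$. Hadamard's inequality now yields

$$F_0^2\gtrsim\frac{\mathcal G_\ell(a^-)\,\mathcal G_\ell(a^+)}{|\det(a^-,a^+)|^2}\ge\Delta_\ell^2\asymp\delta^{-2}.$$

### 4. Decay length

With $z$, $\delta\le1$ and $E$ as above, set $\xi=1/\nu(E,\delta)$. We show that

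$$F_n(z)\lesssim\delta^{-1}e^{-cn/\xi}.\tag{B6}$$

For any $z$ with $\eta=\operatorname{Im}z>0$, define

$$r_n=\eta\operatorname{Im}G_{nn}=\eta^2\sum_j|G_{nj}|^2\le1,\qquad y_n=\frac{|u_n^+|^2}{\sum_{j>n}|u_j^+|^2},$$

and

$$\rho(z)=\overline{r_0}=\int\frac{\eta^2\,d\nu(E')}{|E'-z|^2}.$$

Keeping only $j>n$ in $r_n$ gives $r_n\ge\eta^2|G_{nn}|^2/y_n\ge r_n^2/y_n$. Also $F_0^2=\sum_{i\le0}|G_{i0}|^2/y_0$. Therefore

$$y_n\ge r_n,\qquad y_0\le\frac{r_0}{\eta^2F_0^2},\qquad F_n^2=F_0^2\prod_{j=1}^n\frac1{1+y_j}.\tag{B7}$$

Let $m=\lceil5/\rho\rceil$. For some phase, $\sum_{j=1}^mr_j\ge5$. Consider any other occurrence of the same $m$-letter word. The two restrictions of $G$ to the word have inverses that differ only by self-energies on the two end sites. The restrictions therefore differ by an operator of rank at most two and norm at most $2/\eta$. Their traces differ by at most $4/\eta$, so $\sum r_j\ge1$ on every occurrence.

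By (i), the word recurs in every stretch of $Cm$ sites. Equation (B7) and $1+r_j\ge2^{r_j}$ then give

$$F_n(z)\lesssim\eta^{-1}e^{-c\rho(z)n}.\tag{B8}$$

Now consider the circle $|z'-z|=\delta/2$. On all of it, $F_n(z')\le2/\delta$. On its top quarter, $\operatorname{Im}z'\ge\delta/\sqrt8$ and $\rho(z')\ge1/(50\xi)$, and we use Eq. (B8). The function $\ln F_n$ is subharmonic off $\Sigma$, being the logarithm of the norm of an analytic function. Its value at $z$ is at most its mean over the circle, which proves Eq. (B6).

### 5. Total weight

The last estimate we need is

$$\int\frac{d\nu(E')}{|E'-z|^2}\lesssim\delta^{-2}\xi^{-1}.\tag{B9}$$

From $|u_0^+/u_1^+|^2=(1+y_1)y_0/y_1$ and translation invariance we obtain Kotani's identity [21],

$$\gamma(z):=\overline{\ln|u_0^+/u_1^+|^2}=\overline{\ln(1+y_0)}.$$

Thus $\gamma$ is positive and harmonic in the upper half-plane. Equation (B7) gives $\gamma\ge\rho\ln2$ everywhere. At $z_0=E+i\delta$, Eqs. (B5) and (B7) also give $\gamma(z_0)\lesssim\rho(z_0)$. For $R\ge1$, Harnack's inequality then yields

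$$\nu(E,R\delta)\le2\rho(E+iR\delta)\lesssim\gamma(E+iR\delta)\le R\gamma(z_0)\lesssim R\rho(z_0).$$

Splitting the integral for $\rho(z_0)$ into dyadic shells,

$$\rho(z_0)\le\nu(E,R\delta)+\sum_{j\ge0}\frac{\nu(E,2^{j+1}R\delta)}{(2^jR)^2}\le\nu(E,R\delta)+\frac CR\rho(z_0).$$

Take $R=2C$ and use Eq. (B1) to get $\rho(z_0)\lesssim1/\xi$. Since $|E'-z_0|\le3|E'-z|$ for $E'\in\Sigma$, Eq. (B9) follows.

## Appendix C: Multifractality and transport exponents

### 1. Moments at fixed energy

Let $m_p(z)=\sum_x|x|^p\,\overline{|G_{x0}|^2}$, with the term $x=0$ included when $p=0$. Translation invariance and the symmetry of $G$ give

$$2\overline{F_n^2}=\sum_{|x|>n}(|x|-n)\,\overline{|G_{x0}|^2}.$$

For $\delta\le1$, set $b_p=\delta^2\xi^{1-p}m_p$. Equation (B9) gives $b_0\lesssim1$, and Eqs. (B4) and (B5) give $b_1\asymp1$. For $p\ge2$ we have $m_p\lesssim\sum_{n\ge0}(n+1)^{p-2}\overline{F_n^2}$, so Eq. (B6) gives $b_p\lesssim1$.

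By Hölder's inequality, $\ln b_p$ is convex in $p$, so the upper bound extends to all $p\ge0$. The lower bound at $p=1$ extends as well: interpolate $b_1$ between $b_0$ and $b_p$ if $p>1$, and between $b_p$ and $b_2$ if $p<1$. Hence

$$m_p(z)\asymp\delta^{-2}\,\nu(E,\delta)^{1-p}.\tag{C1}$$

### 2. Integration over energy

With $\eta=1/T$, Parseval's identity reads

$$\tilde M_p(T)=\frac\eta\pi\int m_p(E'+i\eta)\,dE'.$$

The region $\delta>1$ contributes $O(\eta)$, since there $m_p\lesssim\delta^{-2}$ by the Combes-Thomas estimate. Divide the rest into shells $r\le\delta<2r$ with $r=2^j\eta$, $j\ge0$. Each shell lies within distance $3r$ of a maximal $r$-separated set $\{E_i\}\subset\Sigma$. By Eqs. (C1), (B1) and (B2), it contributes $\lesssim\eta r^{-1-\zeta_p}$. The sum over shells is $\lesssim\eta^{-\zeta_p}$.

For $r=\eta$, the disjoint intervals $|E'-E_i|<\eta/2$ give a matching lower bound. This proves the first statement of Eq. (13).

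At fixed $\theta$, the function $k(t)=\|Q(t)\|_2^2=2\sum_{i\le0<j}|(e^{-iHt})_{ij}|^2$ satisfies

$$\tilde k(T)=\frac{2\eta}\pi\int F_0(E'+i\eta)^2\,dE'.\tag{C2}$$

Equations (B4) and (B5) and the same integration give $\tilde k(T)\asymp T^D$, uniformly in $\theta$.

### 3. Removing the time average

The function $k(t)$ is the squared Hilbert-Schmidt norm of the time-integrated bond current. Likewise, $M_2(t)$ is the squared norm of the time-integrated velocity, in the norm defined by the trace per site. The map $[H,\cdot]$ is self-adjoint for both norms. By the spectral theorem, both functions have the form

$$f(t)=\int\frac{1-\cos\omega t}{\omega^2}\,d\lambda(\omega),\qquad\tilde f(T)=\int\frac{d\lambda(\omega)}{\omega^2+4/T^2},$$

with $\lambda$ a finite positive measure. This representation is also used in Ref. [12]. Comparing the integrands gives

$$f(t)\le4\tilde f(t).\tag{C3}$$

Equations (9), (C3), (C2) and (B4) hold for any bounded potential, and together they prove Eq. (11).

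For a lower bound, split the integral for $\tilde f(Rt)$ at $|\omega|=2/t$. Below this frequency $(1-\cos\omega t)/\omega^2\ge t^2/3$, and above it $\omega^{-2}\le2/(\omega^2+4/t^2)$. Thus

$$\tilde f(Rt)\le\tfrac34R^2f(t)+2\tilde f(t).$$

If $\tilde f(T)\asymp T^s$ with $s>0$, a large fixed $R$ gives $f(t)\gtrsim t^s$. Therefore $M_2(t)\asymp t^{\zeta_2}$ and $k(t)\asymp t^D$. Since $M_1=\overline k$, Eq. (13) is proved. Equation (9) then gives the upper bound in Eq. (14), for every Fock state.

## Appendix D: Charge-density wave in the Fibonacci chain

Suppose the lower bound in Eq. (14) fails. Then $w^2/k\to0$ along some sequence of phases $\theta_j$ and times $t_j\to\infty$. We examine the density matrices $\Gamma_j=Q(t_j)^2/k(t_j)$ and show that their energy distribution would have two incompatible properties.

### 1. Weight of an energy window

Let $E\in\Sigma$ and $1/t\le r\le1$. Let $\mathbb 1_I$ be the spectral projection of $H$ on $I=(E-r,E+r)$. Equation (C3) also applies to $\|\mathbb 1_IQ(t)\|_2^2$, so with $\eta=1/t$,

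$$\|\mathbb 1_IQ(t)\|_2^2\le\frac{4\eta}\pi\int\|\mathbb 1_I[P,G(E'+i\eta)]\|_2^2\,dE'.$$

For $|E'-E|\le2r$, the integrand is at most $2/\delta^2$. The shell decomposition and the count below Eq. (B2) bound this part by $C(rt)^D$.

For $|E'-E|>2r$, use $[P,G]=G[H,P]G$ and $\|\mathbb 1_IG\|\le1/r$. Since $\frac\eta\pi\int\|[H,P]G\|_2^2\,dE'=2$, this part is at most $8/r^2$. Dividing by $k\asymp t^D$, we obtain

$$\limsup_j\operatorname{Tr}\Gamma_j\mathbb 1_I\lesssim r^D.\tag{D1}$$

### 2. Convergence to the density of states

Let $\Pi=(-1)^n$. For the charge-density wave, $\|[\Pi,Q]\|_2^2=8w^2$, and in general $\|[H,Q]\|_2\le2\sqrt2$. Since $\Pi H\Pi=W-H_0$, both $[H_0,Q]$ and $[W,Q]$ have Hilbert-Schmidt norm $\lesssim1+w$. In trace norm, therefore,

$$\|[H_0,\Gamma_j]\|_1+\|[W,\Gamma_j]\|_1\lesssim\frac{1+w}{\sqrt k}\to0.\tag{D2}$$

Place the origin of the phase circle at the midpoint of the arc where $v=h$. For each integer $l$, let $\tau_l^j$ be the complex measure on the circle with mass $\Gamma_j(n,n+l)$ at $\theta_j+(n+l/2)b$, for every $n$. Its total variation is at most one. Along a subsequence, $\tau_l^j\to\tau_l$ weakly for all $l$. We identify these limits in three steps.

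*Hopping.* Multiply the $(n,n+l)$ entry of $[H_0,\Gamma_j]$ by $e^{2\pi iq[\theta_j+(n+l/2)b]}$, with $q$ an integer, and sum over $n$. By Eq. (D2), the limiting Fourier coefficients obey

$$\sin(\pi qb)\,[\hat\tau_{l+1}(q)-\hat\tau_{l-1}(q)]=0.$$

Since $b$ is irrational, $\tau_l-\tau_{l'}$ is a multiple of Lebesgue measure whenever $l-l'$ is even.

*Potential.* Let $O_l$ be the set of $x$ such that $v$ is continuous at both points $x\pm lb/2$ and takes different values there. It is open, symmetric under $x\to-x$, and nonempty for $l\ne0$. The total variation of $\tau_l^j$ on $O_l$ is at most $\|[W,\Gamma_j]\|_1/2h$, so $\tau_l$ vanishes there.

If $x\ne0,\frac12$, the functions $s\mapsto v(x+s)$ and $s\mapsto v(x-s)$ differ on an open set. The points $l'b/2$ are dense for each parity of $l'$, so $x$ lies in some $O_{l'}$ of each parity. By the previous step, every $\tau_l$ has constant density near $x$, and the same density near $-x$. Hence $\tau_l$ equals $c_l\,dx$ plus possible atoms at $0$ and $\frac12$. These atoms depend only on the parity of $l$, and $c_l=0$ for $l\ne0$.

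*Positivity.* Since $\Gamma_j\ge0$, the Cauchy-Schwarz inequality gives, for bounded $g$,

$$\Big|\int g\,d\tau_l^j\Big|^2\le\int|g(x+lb/2)|^2\,d\tau_0^j(x).\tag{D3}$$

Thus $|\tau_l(\{x\})|^2\le\tau_0(\{x-lb/2\})$. The right side tends to zero as $l\to\infty$, because the points are distinct. The atoms therefore vanish, so $\tau_0=dx$ and $\tau_l=0$ for $l\ne0$.

Now $\operatorname{Tr}\Gamma_jH^m=\sum_{|l|\le m}\int g_l\,d\tau_l^j$, where the $g_l$ are step functions with finitely many jumps and $g_0(\theta)=(H^m)_{00}$. By Eq. (D3) and $\tau_0=dx$, small neighborhoods of the jumps contribute arbitrarily little. Hence

$$\operatorname{Tr}\Gamma_jH^m\to\int g_0\,dx=\int E^m\,d\nu(E)$$

for every $m$. The energy distribution of $\Gamma_j$ thus converges weakly to $\nu$.

Together with Eq. (D1), this gives $\nu(I)\lesssim r^D$ for all $E\in\Sigma$ and $r\le1$. By the mass distribution principle, $\dim\nu\ge D$, which contradicts (iii). This proves Eq. (14).
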